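\documentclass{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{exam}[theorem]{Example}

\newcommand{\eps}{\varepsilon}
\newcommand{\vol}{\mathit{vol}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\LP}{L_{\mathrm{conf}}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\down}[2]{\lfloor #1\rfloor_{#2}}

\begin{document}

\title{Optimal Rounding for Two-Dimensional Orthogonal Packing Problems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The best approximation algorithms for two- and three-dimensional bin packing
round the rectangles to a small number of types. The published method loses a
factor of $3/2$ in this step, and every method loses at least $4/3$. We show that
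$4/3$ can be achieved. For integer sizes and containers of side $W$, the
number of types is polylogarithmic in $W$.

As a consequence, two-dimensional bin packing can be approximated in deterministic
polynomial time within a factor of $1+\ln(4/3)+\eps<1.288$, up to an additive term
that is polylogarithmic in $W$. The best published factor is $1.406$, and no
factor below $4/3$ follows from the guillotine conjecture of Bansal and Khan
by the known reduction. The guarantee holds against the configuration linear
program, the strongest lower bound that can be obtained by modifying the volumes
of individual boxes. With the same kind of additive term, the factor for
three-dimensional strip packing drops from $3/2$ to $4/3$, and the factor for
three-dimensional bin packing from $2.54$ to $2.255$.
\end{abstract}

\section{Introduction}
\label{sec:intro}

Finding the smallest number of identical sheets from which a given list of
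rectangles can be cut is the {\em two-dimensional orthogonal bin packing problem}
(OBPP-$2$). It is the basic model for cutting panels and for loading flat goods,
and it is contained in three-dimensional strip packing (SPP-$3$) and bin packing
(OBPP-$3$). Exact and approximate methods for these problems both depend on lower
bounds that can be computed and that are close to the optimum.

Fekete and Schepers~\cite{FS} unified the classical bounds by means of
{\em conservative scales}: each box receives a modified volume, in such a way
that the contents of one container never have modified volume above one. They
point out that such a bound looks at one box at a time, and that this limits its
strength. The best bound of this kind, with arbitrary modified volumes, is the
value $\LP$ of the {\em configuration linear program}. In two dimensions it can
be approximated arbitrarily well in polynomial time~\cite{BCJPS}. This leaves
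the question of how close to $\LP$ an actual packing can be.

The asymptotic approximation factor for the OBPP-$2$ has been lowered from
$2.125$~\cite{CGJ} to $2$~\cite{KR}, to the harmonic constant
$T_\infty\approx1.691$~\cite{Caprara}, to $1+\ln T_\infty$~\cite{BCS}, to
$3/2$~\cite{JP}, and in 2014 to $1+\ln(3/2)<1.406$~\cite{BK}, omitting
arbitrarily small $\eps$. A factor below $1+1/2196$ is ${\cal NP}$-hard to
achieve~\cite{BCKS,CC}; see~\cite{survey} for a survey. The last two
improvements rest on {\em rounding}. Jansen and Pr\"adel~\cite{JP} rearrange a
packing so that each container has a free strip, which increases the number of
containers by a factor of $3/2$. The free space lets them reduce the large boxes
to a few types. Bansal and Khan~\cite{BK} combine this with the Round and Approx
method of~\cite{BCS}, which turns a rounding loss $\rho$ into the factor
$1+\ln\rho$. They also show that rounding to few types has to lose at least
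$4/3$, and they conjecture that guillotine packings lose no more than that. By the
approximation scheme of~\cite{BLS}, the conjecture would give a factor of $4/3$.
The loss of $3/2$ also determines the best published factors in three
dimensions, $3/2$ for the SPP-$3$~\cite{JP3} and $3T_\infty/2\approx2.54$ for
the OBPP-$3$~\cite{KKR}.

In this paper we give a rounding with the optimal loss of $4/3$. For integer
sizes, containers of side $W$, and any fixed $\eps>0$, it leads to a deterministic
polynomial-time algorithm for the OBPP-$2$ that uses at most
\[
  \bigl(1+\ln\tfrac43+\eps\bigr)\LP+(\log W)^{C}
\]
containers. Here $1+\ln\frac43<1.288$, and $C$ depends only on $\eps$. For the
SPP-$3$ and the OBPP-$3$ we get the factors $4/3+\eps$ and
$4T_\infty/3+\eps<2.255$.

These results have one limitation. Our additive term depends on the number of
bits of $W$, whereas those cited above are constant. It is negligible whenever
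$\log W=\OPT^{o(1)}$, but we claim no improvement for instances with very long
numbers and a small optimum. For the OBPP-$2$ with quasi-polynomially bounded $W$,
a constant additive term can be had in quasi-polynomial time.

The idea is to round without first clearing a strip. We sweep a packing from one
corner of the container and move the boundaries of the boxes towards that corner,
using a finer grid for each successive box. In each direction a box gains room on
one side and loses room on the other. A net loss in one direction can be repaired
by exchanging boxes between containers. Only a box with a net loss in both
directions has to be given up, and this happens for essentially one of the four
corners.

Section~\ref{sec:prelim} collects notation and known tools. The sweep is
described in Section~\ref{sec:sweep}. Section~\ref{sec:round} derives the rounding
theorem and shows that its factor is best possible, and Section~\ref{sec:bounds}
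applies it to the three packing problems.

\section{Preliminaries}
\label{sec:prelim}

\subsection{Basic Setup}

We are given a set $V$ of $n\ge2$ two-dimensional {\em boxes} with sizes
$w_1(b),w_2(b)\in\{1,\dots,W\}$. The {\em container} is the square $[0,W]^2$,
where $W\ge4$. A container of size $W_1\times W_2$ is reduced to this case by
scaling both axes to $W=W_1W_2$. The {\em volume} of a box is
$\vol(b):=w_1(b)w_2(b)/W^2$.

A {\em packing} places rectangles in one container, parallel to the axes, without
rotation, and with disjoint interiors. Rounding all coordinates down preserves a
packing of rectangles with integer sizes, so we assume that coordinates are
integers. We write $\OPT$ for the optimal value of the problem at hand.

Throughout, $1/\eps\ge10$ is a fixed integer. A {\em constant} may depend on
$\eps$ and on nothing else, and $C$ stands for various constants. The factor
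hidden in $O(\eps)$ is absolute. The function $\log$ has base two. For a discrete
set $A$ of reals, $\down{x}{A}$ is the largest element of $A$ that is at most $x$.

\subsection{Fractional Packings}

A {\em fractional packing} is a list of packings $P$ with weights $z_P>0$. A
packing in the list may contain several copies of a box. The {\em value} is
$z:=\sum_P z_P$. The {\em demand} $d(b)$ is the total weight of the packings
containing $b$, counted with multiplicity. Clearly
\begin{equation}\label{eq:volume}
  \sum_{b\in V}d(b)\,\vol(b)\le z .
\end{equation}
Any demand can be lowered to a prescribed value by deleting copies of the box,
which requires splitting at most one packing of the list into two.

We call a fractional packing {\em proper} if all demands are $1$ and no packing
repeats a box. The smallest value of a proper fractional packing is $\LP$, so
$\LP\le\OPT$. By duality, $\LP$ is the largest total of nonnegative modified
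volumes under which every packable subset of $V$ has volume at most one. The
volumes obtained from a conservative scale have this property~\cite{FS}.

\begin{theorem}[Bansal, Caprara, Jansen, Pr\"adel, and Sviridenko~\cite{BCJPS}]
\label{thm:lp}
A proper fractional packing of value at most $(1+\eps)\LP+C$ can be computed in
polynomial time.
\end{theorem}

\subsection{Shelves and Linear Grouping}

Parts (a) and (b) of the next lemma are standard properties of the shelf algorithm
Next Fit Decreasing Height~\cite{CGJT}. Part (c) is due to Li and
Cheng~\cite{LC}; a proof is also given in~\cite{KKR}.

\begin{lemma}\label{lem:shelf}
The following packings can be found in polynomial time.
\begin{enumerate}
\item[(a)] Boxes of total volume $v$ fit into $4v+3$ containers.
\item[(b)] Boxes with sides at most $\mu W$ and total volume at most $c-2\mu$ fit
into any rectangle of volume $c$ inside the container.
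\item[(c)] Three-dimensional boxes with heights $h(b)\le1$, whose bases satisfy
$\sum_b h(b)\vol(b)=v$, fit into $[0,W]^2\times[0,4v+8]$.
\end{enumerate}
\end{lemma}

We also use the linear grouping of Fernandez de la Vega and Lueker~\cite{FL}, in
the fractional form of~\cite{KR}. Consider finitely many objects $b$ with sizes
$s(b)$ and masses $m(b)\ge0$, and a finite set $Q$ with $\min Q\le s(b)\le\max Q$
for all $b$. We call $Q$ {\em $\Delta$-fine} if, for any two consecutive elements
of $Q$, the objects with sizes strictly between them have mass at most $\Delta$.
Adding points to $Q$ or lowering masses preserves this property.

\begin{lemma}\label{lem:group}
\begin{enumerate}
\item[(a)] The set $Q$ can be made $\Delta$-fine by adding at most
$\sum_b m(b)/\Delta$ of the sizes.
\item[(b)] Let $Q$ be $\Delta$-fine, and let each object $b$ provide capacity
$m(b)$ at the point $\down{s(b)}{Q}$. Then all mass except at most $\Delta$ can be
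assigned within the capacities, with the mass of each $b$ going only to points
$q\ge s(b)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), scan the sizes upwards. Add the current size whenever the mass above the
last point of $Q$, up to and including this size, exceeds $\Delta$.

For (b), lay out the objects by nonincreasing size as consecutive half-open
intervals of lengths $m(b)$, starting at $0$. Assign the mass at a position
$p\ge\Delta$ to the capacity provided at position $p-\Delta$. Let $b$ and $b'$ be
the objects at $p$ and $p-\Delta$, so that $s(b)\le s(b')$. If
$\down{s(b')}{Q}<s(b)$, both sizes lie strictly between the same two consecutive
elements of $Q$. But such objects occupy a half-open interval of length at most
$\Delta$, which cannot contain both positions.
\end{proof}

Thus rounding {\em one} size {\em down} is almost free. Two sizes cannot be
treated in this way, because a narrower box may always be a taller one. This is
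the difficulty that the sweep has to overcome.

\section{Sweeping from a Corner}
\label{sec:sweep}

Write a placed rectangle $r$ as $[x_1^-(r),x_1^+(r)]\times[x_2^-(r),x_2^+(r)]$. We
say that $r$ {\em precedes} $r'$ if $x_i^+(r)\le x_i^-(r')$ for $i=1$ or $i=2$.
The following fact is known from the sequence pairs of Murata et
al.~\cite{Murata}; we include a short proof.

\begin{lemma}\label{lem:order}
The rectangles of a packing can be numbered $r_0,r_1,\dots$ so that each one
precedes all later ones.
\end{lemma}

\begin{proof}
For $r\ne r'$, draw an arc $r\to r'$ if $r$ does not precede $r'$, that is, if
$x_i^+(r)>x_i^-(r')$ for both $i$. It suffices to show that there is no directed
cycle, for then we can number so that all arcs point to smaller numbers. A cycle of
length two would be a pair of overlapping rectangles.

On a shortest cycle, let $r$ have the smallest $x_1^+$, and let $p\to r\to s$ be
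its arcs. Then $p\neq s$, and there is no arc $p\to s$. Since
$x_1^+(p)\ge x_1^+(r)>x_1^-(s)$, this forces $x_2^+(p)\le x_2^-(s)$. Hence
\[
 x_2^+(s)>x_2^-(s)\ge x_2^+(p)>x_2^-(r)
 \qquad\mbox{and}\qquad
 x_1^+(s)\ge x_1^+(r)>x_1^-(r).
\]
So $s\to r$, which gives a cycle of length two.
\end{proof}

Each rectangle in this order will be rounded on its own grids.

\begin{definition}[Grid Sequences]\label{def:grid}
Let $1/\mu$ and $\mu W$ be positive integers, and let $Q_0,Q_1,\dots$ be sets of
positive integers. The associated {\em grid sequence} is given by
$G_0:=\{0,\mu W,2\mu W,\dots,W\}$ and
\[
 G_{t+1}:=\bigl\{\,g\pm q \;\bigm|\; g\in G_t,\
   q\in\{0\}\cup\{1,2,4,8,\dots\}\cup Q_t\,\bigr\}\cap[0,W].
\]
We abbreviate $\down{x}{G_t}$ by $\down{x}{t}$. At {\em level} $t$, the {\em room}
of an interval $[x^-,x^+]\subseteq[0,W]$ with integer ends is
$[\down{x^-}{t},\down{x^+}{t+2}]$. The interval is {\em safe} at this level if
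\[
 \dist(x^+,G_t)\le\dist(x^-,G_t).
\]
The room of a rectangle is the product of the rooms of its two intervals.
\end{definition}

The grids are nested, and each is symmetric under the reflection $x\mapsto W-x$.

\begin{lemma}\label{lem:room}
Consider an interval $[x^-,x^+]$ of length $w$ at level $t$.
\begin{enumerate}
\item[(a)] Its room has length at least $w-\mu W$.
\item[(b)] Its room has length at least $q$, for every $q\in Q_{t+1}$ with $q\le w$.
\item[(c)] If the interval is safe, then $\omega:=\down{x^+}{t+1}-\down{x^-}{t}$
satisfies $\omega\ge w$, and the room has length at least $\omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) holds because $G_0\subseteq G_{t+2}$. In (b), the point
$\down{x^-}{t}+q$ is at most $x^+$ and belongs to $G_{t+2}$.

For (c), let $g$ be a point of $G_t$ nearest to $x^+$, and let $e:=|g-x^+|$. We
claim that $G_{t+1}$ has a point in $[x^+-e,x^+]$. If $g\le x^+$, take $g$.
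Otherwise choose a power of two $p$ with $e\le p<2e$. Then
$x^+-e<g-p\le x^+$, and $x^+-e\ge0$ because $0\in G_t$. So $g-p\in G_{t+1}$. By
the claim,
\[
 x^+-\down{x^+}{t+1}\;\le\; e\;\le\;\dist(x^-,G_t)\;\le\; x^--\down{x^-}{t},
\]
which says that $\omega\ge w$. Finally, $\down{x^+}{t+2}\ge\down{x^+}{t+1}$.
\end{proof}

If an interval is not safe at some level, then its mirror image is safe at that
level. However, reflecting a packing also changes the order of its rectangles, and
so their levels. A random shift of the levels makes up for this.

\begin{definition}[Sweeps]\label{def:sweep}
A {\em sweep} of a packing with at most $k$ rectangles consists of three steps.
\begin{enumerate}
\item In each of the two directions independently, reflect the packing with
probability $1/2$.
\item Number the rectangles of the reflected packing as in Lemma~\ref{lem:order}.
\item Choose $s\in\{0,\dots,k/\eps-1\}$ uniformly and independently, and give $r_j$
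the level $2(s+j)$.
\end{enumerate}
\end{definition}

A sweep has $4k/\eps$ equally likely outcomes. It uses only grids $G_t$ with
$t<t^*:=2(k/\eps+k)$.

\begin{theorem}\label{thm:sweep}
In every outcome of a sweep, the rooms lie in the container and have disjoint
interiors. Each rectangle has a safe interval in at least one direction with
probability at least $\frac34(1-\eps)$.
\end{theorem}

\begin{proof}
Let $r$ come before $r'$, with levels $t$ and $t'\ge t+2$. In some direction $i$ we
have $x_i^+(r)\le x_i^-(r')$. As the grids are nested,
$\down{x_i^+(r)}{t+2}\le\down{x_i^-(r')}{t'}$. So the two rooms are separated in
direction $i$.

Now fix a rectangle and an integer $a$ with $k-1\le a\le k/\eps-1$. For each of
the four choices of reflections, exactly one value of $s$ gives the rectangle the
level $2a$. Since $G_{2a}$ is symmetric, each of its two intervals is safe at this
level in at least one of its two orientations. So at most one of the four choices
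leaves both intervals unsafe. There are more than $(1-\eps)k/\eps$ values of $a$,
and each contributes at least three of the $4k/\eps$ outcomes.
\end{proof}

\begin{exam}\label{ex:pinwheel}
Let $W$ be even and let $0<c<W/2$ be an integer. Two boxes of size
$(\frac W2+c,\frac W2-c)$ and two of size $(\frac W2-c,\frac W2+c)$ fit into the
four corners of a container, around a square hole. None of them can be enlarged. An
interval that ends at $W$ is safe at every level. So in every outcome of a sweep,
the three boxes that do not touch the origin have a safe interval.
\end{exam}

\section{Rounding to Few Types}
\label{sec:round}

We now turn the sweep into a statement about whole instances. Given two thresholds
$\mu<\delta$, call a side {\em short} if it is at most $\mu W$, and {\em long} if
it exceeds $\delta W$. A box with a side in between is {\em medium}. Any other box is
{\em big} if both sides are long, and {\em thin} otherwise. Short sides are not
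rounded; we only keep track of how much space they take in total.

\begin{definition}[Types, Slots, and Patterns]
A {\em type} is a pair $\tau=(\tau_1,\tau_2)$ whose entries are integers in
$(\delta W,W]$ or the symbol $*$. A box $b$ {\em conforms} to $\tau$ if, for
$i=1,2$, either $w_i(b)$ is short and $\tau_i=*$, or $\tau_i$ is an integer and
$\delta W<w_i(b)\le\tau_i$. The {\em load} $\ell(b)$ of a big or thin box is the
product of $w_i(b)/W$ over its short sides.

A {\em slot} of type $\tau$ is a rectangle with sides $s_1,s_2$ such that
$s_i=\tau_i$ whenever $\tau_i\ne*$. Its {\em capacity} is the product of $s_i/W$
over all $i$ with $\tau_i=*$. A {\em pattern} is a packing of slots.
\end{definition}

Empty products are $1$, so a big box has load $1$ and uses up a whole slot. For all
big and thin boxes,
\begin{equation}\label{eq:load}
 \vol(b)\le\ell(b)\le\vol(b)/\delta^2 .
\end{equation}

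\begin{theorem}[Rounding Theorem]\label{thm:round}
Let a fractional packing of value $z$ with demands $d(b)\le1$ be given. In
polynomial time we can choose $\delta,\mu,k$ with $k\mu=\eps$ from a finite list
that depends only on $\eps$, and compute the following, where $K\le(\log W)^C$:
\begin{enumerate}
\item[(a)] a set $V_0\subseteq V$ with $\sum_{b\in V_0}d(b)\vol(b)\le7\eps z+K$;
\item[(b)] at most $K$ types $\tau$, and a partition of $V\setminus V_0$ into sets
$V_\tau$ of boxes conforming to $\tau$;
\item[(c)] at most $K$ patterns $\pi$ with at most $k$ slots each, and weights
$y_\pi\ge0$, such that
\[
 \sum_\pi y_\pi\le\frac{4z}{3(1-\eps)}
 \qquad\mbox{and}\qquad
 \sum_\pi y_\pi\,c_\tau(\pi)\ge\sum_{b\in V_\tau}d(b)\ell(b)
 \quad\mbox{for all }\tau .
\]
\end{enumerate}
Here $c_\tau(\pi)$ is the total capacity of the slots of type $\tau$ in $\pi$.
\end{theorem}

The proof takes the next three subsections.

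\subsection{Choosing the Thresholds}
\label{sec:param}

For a reciprocal $\delta$ of a positive integer, put
\[
 \lambda:=\Bigl(2+\frac{2}{\delta^2}\Bigr)\Bigl(3+\frac{1}{\eps\delta}\Bigr)^{1/\delta},
 \qquad \eta:=\frac{\eps}{6\lambda},
 \qquad k:=\Bigl(\frac{\lambda}{\eta}\Bigr)^2,
 \qquad \mu:=\frac{\eps}{k}.
\]
Then $\mu<\eta<\delta$, and $1/\eta$ and $1/\mu$ are integers. Start with
$\delta=\eps$ and use each $\mu$ as the next $\delta$, until there are $2/\eps$
choices. After multiplying all sizes by a constant, we may assume that $\delta W$,
$\eta W$, and $\mu W$ are integers for all of them. Every box is medium for at most
two choices. By~(\ref{eq:volume}), there is a choice for which the medium boxes
satisfy $\sum d(b)\vol(b)\le\eps z$. We fix this choice.

Next consider the thin boxes that have a long side. Take this side as the size and
$d(b)\ell(b)$ as the mass. The total mass is at most $z/\delta$. By
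Lemma~\ref{lem:group}(a) we can extend $\{\delta W+1,W\}$ to an $\eps z$-fine set
$Q_0$ with $|Q_0|\le2+1/(\eps\delta)$. The {\em lower type} of a thin box has the
entry $*$ for each short side, and $\down{w_i(b)}{Q_0}$ for a long side.

\subsection{Thin Boxes}

A sweep needs a packing with few rectangles, so we first replace the thin boxes by
slots. Reductions with this purpose appear in~\cite{BCJPS,KS}. We need the
capacities only in expectation, and this allows a short argument that combines a
random offset with the normal patterns of~\cite{CW}.

\begin{lemma}\label{lem:thin}
Let $P$ be a packing of big and thin boxes. In polynomial time we can discard thin
boxes of total volume at most $\eps$ and compute a probability distribution on
packings with the following properties. Every outcome has integer coordinates and
consists of the big boxes of $P$ and of slots, at most $k$ rectangles in all. For
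each type, the expected capacity of its slots equals the total load of the
remaining thin boxes with that lower type.
\end{lemma}

\begin{proof}
Shorten each long side of a thin box to its value in the lower type. Let $\Sigma$
be the set of all sums of elements of $Q_0$, with repetitions, that are at most
$W$. It includes $0$. Such a sum has fewer than $1/\delta$ terms, so
$|\Sigma|\le(3+1/(\eps\delta))^{1/\delta}$.

We treat the two directions in the same way and independently. Fix one. Let $X$
consist of $0$, $W$, and the coordinates of the big boxes, so $|X|\le2+2/\delta^2$.
The set $Y:=X+\Sigma$ has at most $\lambda$ elements. Discard every box whose
interval $[x^-,x^+]$ in this direction is short and for which $[x^--\eta W,x^+]$
meets $Y$. These boxes lie in $\lambda$ strips of width $(\eta+2\mu)W\le3\eta W$.
Over both directions, their original volume is at most $6\lambda\eta=\eps$.

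Choose $\theta\in\{0,\dots,\eta W-1\}$ uniformly, and put
\[
 A:=\Bigl(\bigl(X\cup\{\theta,\theta+\eta W,\theta+2\eta W,\dots\}\bigr)+\Sigma\Bigr)\cap[0,W].
\]
Then $|A|\le\lambda+(1/\eta+1)|\Sigma|\le\lambda/\eta$. Replace every coordinate
$x$ by $\down{x}{A}$. This map is monotone, so after both directions have been
treated the images of the boxes have disjoint interiors. At most
$(\lambda/\eta)^2=k$ images have positive area, and we drop the others. The big
boxes do not move, because $X\subseteq A$. If $a\in A$, $q\in Q_0$, and $a+q\le W$,
then $a+q\in A$. So a shortened long side does not get any shorter. We can therefore
trim the image of each thin box to a slot of its lower type.

We claim that each remaining short interval $[x^-,x^+]$ keeps its length in
expectation. The interval $J:=[x^--\eta W,x^+]$ misses $Y$, and hence
$\Sigma$. Let $\Sigma'$ be the set of elements of $\Sigma$ to the left of $J$. It
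contains $0$. On $J$, the set $A$ coincides with the periodic set
$\theta+\eta W\mathbb{Z}+\Sigma'$, whose gaps are at most $\eta W$. For an integer
$x\in[x^-,x^+]$, the difference $x-\down{x}{A}$ therefore depends only on
$x-\theta$ modulo $\eta W$. Its mean is the same for $x^-$ and $x^+$, as claimed.
Since the two directions are independent, the slot of a remaining thin box $b$ has
expected capacity $\ell(b)$.

It remains to reduce the number of outcomes. Each candidate point for $A$ is
either fixed or of the form $\theta+c$. The range of $\theta$ thus splits into
polynomially many intervals of integers on which all comparisons among these
points and the coordinates of the boxes have fixed results. On such an interval
every $\down{x}{A}$ that we use is affine in $\theta$. Moving its probability to
its two ends in equal parts leaves all expected lengths unchanged.
\end{proof}

Delete the medium boxes from the given fractional packing and apply
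Lemma~\ref{lem:thin} to each packing $P$. Give each outcome the weight $z_P$ times
its probability. The total weight is still $z$, and the big boxes keep their
demands. From now on, the capacity of a type means the weighted sum of the
capacities of its slots.

We want to assign the demands of the boxes fractionally to conforming types, where
one unit of demand of $b$ takes capacity $\ell(b)$. The {\em loss} of an assignment
is the sum, over all boxes, of $\vol(b)$ times the unassigned demand. The remaining
boxes with two short sides are assigned to $(*,*)$. For the other thin boxes we use
Lemma~\ref{lem:group}(b), once for each direction of the long side. By
(\ref{eq:load}), the medium and thin boxes then cause a loss of at most
\begin{equation}\label{eq:thinloss}
 \underbrace{\eps z}_{\text{medium}}+\underbrace{\eps z}_{\text{discarded}}
 +\underbrace{2\eps z}_{\text{grouping}}=4\eps z .
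\end{equation}

\subsection{Big Boxes}
\label{sec:big}

We construct a grid sequence that starts with the set $Q_0$ above. Suppose that
$G_t$ has been defined, where $1\le t<t^*$, and put
\[
 \Delta_t:=\frac{\eps z}{t^*\,|G_t|^2}.
\]
Give each big box the mass $d(b)$. The total mass is at most $z/\delta^2$. Extend
$Q_0$ to a set $Q_t$ that is $\Delta_t$-fine both for the widths and for the heights
of the big boxes. This determines $G_{t+1}$, and
\[
 |Q_t|\le|Q_0|+\frac{2t^*|G_t|^2}{\eps\delta^2},
 \qquad
 |G_{t+1}|\le2|G_t|\bigl(|Q_t|+\log W+2\bigr).
\]
Since $t^*$ is bounded by a constant, all these sets have size at most
$(\log W)^C$.

Apply a sweep with these grids to each packing from the previous subsection, and
divide its weight equally among the outcomes. Each outcome becomes a pattern as
follows.
\begin{itemize}
\item A slot is replaced by a slot of the same type inside its room. By
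Lemma~\ref{lem:room}(b), a side from $Q_0$ still fits. By Lemma~\ref{lem:room}(a),
the capacity drops by at most $2\mu$. A slot of area zero is omitted.
\item Suppose that a big box $b$ has level $t$ and is safe in direction $1$. Let
$\omega\ge w_1(b)$ be the number from Lemma~\ref{lem:room}(c). We put a slot of type
$(\omega,\down{w_2(b)}{Q_{t+1}})$ into its room, and say that this slot has
{\em class} $(t,1,\omega)$. It fits by Lemma~\ref{lem:room}(b) and (c).
\item A big box that is safe only in direction $2$ gives a slot of class
$(t,2,\omega)$ in the symmetric way. A big box without a safe interval gives no slot.
\end{itemize}
By Theorem~\ref{thm:sweep} these are patterns with at most $k$ slots. The number $K$
of possible types is at most $(\log W)^C$.

The slots for thin boxes have lost a total capacity of at most $2\mu kz=2\eps z$.
We withdraw that much load from the assignment, which raises the
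loss~(\ref{eq:thinloss}) to at most $6\eps z$. Then we multiply the weights of all
patterns by $4/(3(1-\eps))$.

For a big box $b$ and a class $\kappa$, let $m_\kappa(b)$ be the total weight of the
slots of class $\kappa$ that come from copies of $b$. Theorem~\ref{thm:sweep} gives
$\sum_\kappa m_\kappa(b)\ge d(b)$. Lower these numbers until equality holds.

Consider a class $\kappa=(t,1,\omega)$. All its slots have width $\omega$, and all
boxes with $m_\kappa(b)>0$ have width at most $\omega$. So only the heights matter.
Box $b$ provides capacity at least $m_\kappa(b)$ at height
$\down{w_2(b)}{Q_{t+1}}$. Since $m_\kappa(b)\le d(b)$, the set $Q_{t+1}$ is
$\Delta_{t+1}$-fine for these masses. By Lemma~\ref{lem:group}(b), all but
$\Delta_{t+1}$ of the mass can be assigned to conforming slots of the class. The
classes $(t,2,\omega)$ are symmetric.

As $\omega$ is a difference of two points of $G_{t+1}$, there are at most
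$2|G_{t+1}|^2$ classes of level $t$. At most $t^*/2$ levels occur. The big boxes
therefore cause a loss of at most
\[
 \sum_t 2|G_{t+1}|^2\Delta_{t+1}\le\frac{t^*}{2}\cdot\frac{2\eps z}{t^*}=\eps z .
\]

We have shown that some fractional assignment has loss at most $7\eps z$.
Minimizing the loss is a linear program with one equation for each box, which
includes a variable for its unassigned part, and one capacity constraint for each
type. In a basic optimal solution, at most $K$ boxes have more than one positive
variable. Let $V_0$ consist of these boxes and of the unassigned ones, and let
$V_\tau$ consist of the boxes assigned entirely to $\tau$. As $d(b)\vol(b)\le1$,
this gives (a), (b), and the inequalities in (c). Finally, minimize
$\sum_\pi y_\pi$ subject to the $K$ capacity inequalities in (c). A basic solution
uses at most $K$ patterns. All lists above have polynomial length, because $\log W$
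is bounded by the length of the input. This proves Theorem~\ref{thm:round}.\qed

\subsection{Optimality of the Factor}

Suppose that all sides exceed $W/3$, and apply Theorem~\ref{thm:round} to an
optimal solution. Enlarge each box of $V_\tau$ to the size $\tau$, and each of the
at most $9(7\eps\OPT+K)$ boxes of $V_0$ to the whole container. The new instance has
at most $K+1$ different sizes and fits into $(4/3+O(\eps))\OPT+10K$ containers.
Bansal and Khan~\cite{BK} showed that a constant number of sizes does not allow a
factor below $4/3$. The following version of their bound covers our number of
sizes, and even $o(W)$ sizes.

\begin{prop}\label{prop:tight}
For every $m\ge1$ there is an instance with $W=8m$, all sides above $W/3$, and
$\OPT=m$ with the following property. If the boxes are enlarged so that at most $K$
different sizes remain, then at least $4m/3-K/6$ containers are needed.
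\end{prop}

\begin{proof}
Take the four boxes of Example~\ref{ex:pinwheel} for each $c=1,\dots,m$. In any
packing, a box with sides above $W/3$ has one of the four points
$\{W/3,2W/3\}^2$ in its interior. So a container holds at most four boxes, and
$\OPT=m$.

If a container holds four boxes, each covers one of the points. The two widths in
each row of points add up to at most $W$, and so do the two heights in each column.
Hence the eight sides add up to at most $4W$. Every original box has $w_1+w_2=W$, so
none of the four has been enlarged. At most $2K$ boxes keep their size, so at most
$K/2$ containers hold four boxes. The number $N$ of containers satisfies
$3N+K/2\ge4m$.
\end{proof}

\section{Bounds for Orthogonal Packing Problems}
\label{sec:bounds}

To get packings from Theorem~\ref{thm:round}, we have to fill the slots.

\begin{lemma}\label{lem:fill}
Consider a slot of capacity $c$ and a list of boxes that conform to its type. We can
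pack into the slot either the whole list or an initial part of load at least
$c-3\mu$.
\end{lemma}

\begin{proof}
If the type has no $*$, pack the first box. If it has one $*$, stack the boxes in
that direction until the next one does not fit. This leaves less than $\mu$ unused.
For the type $(*,*)$ we may assume $c>3\mu$. Take the longest initial part of load at
most $c-2\mu$, and use Lemma~\ref{lem:shelf}(b). The next box has load at most
$\mu^2$.
\end{proof}

\subsection{Two-Dimensional Bin Packing}

We follow the Round and Approx method~\cite{BCS,BK}. Packings drawn from the linear
program take care of a quarter of each type, and patterns take care of the rest.

\begin{theorem}\label{thm:main}
For every fixed $\eps>0$, there is a deterministic polynomial-time algorithm for the
OBPP-$2$ that uses at most
\[
 \bigl(1+\ln\tfrac43+\eps\bigr)\LP+(\log W)^C
\]
containers. In particular, $\LP\le\OPT\le1.288\,\LP+(\log W)^{O(1)}$.
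\end{theorem}

\begin{proof}
Compute a proper fractional packing of value $z\ge1$ by Theorem~\ref{thm:lp}, and
apply Theorem~\ref{thm:round} to it.

Draw $m:=\lceil z\ln\frac43\rceil$ packings independently, choosing $P$ with
probability $z_P/z$. A given box is in none of them with probability
$(1-1/z)^m\le3/4$. Let $Z_\tau$ be the load of the boxes of $V_\tau$ that are in
none of them, so that $\mathbb{E}Z_\tau\le\frac34\sum_{b\in V_\tau}\ell(b)$.
By~(\ref{eq:load}), changing one draw changes $Z_\tau$ by at most $1/\delta^2$. The
Efron--Stein inequality gives $\mathrm{Var}\,Z_\tau\le m/\delta^4$. So
\[
 \Phi:=\sum_\tau(Z_\tau-\mathbb{E}Z_\tau)^2
\]
has expectation at most $Km/\delta^4$. The function $\Phi$ is a quadratic polynomial
in the indicators of the missed boxes. Given some of the draws, the probability that
two particular boxes are both missed is easy to compute. Hence the method of
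conditional expectations finds $m$ packings with $\Phi\le Km/\delta^4$. For these,
\begin{equation}\label{eq:dev}
 \sum_\tau|Z_\tau-\mathbb{E}Z_\tau|\le\sqrt{K\Phi}\le\frac{K\sqrt m}{\delta^2}
 \le\eps m+\frac{K^2}{\eps\delta^4}.
\end{equation}
We use one container for each of these packings, deleting repeated boxes.

Next we open $\lceil\frac34y_\pi\rceil$ containers with pattern $\pi$, for each
$\pi$. Their number is $N\le z/(1-\eps)+K$, and their slots of type $\tau$ have
total capacity at least $\mathbb{E}Z_\tau$. Fill these slots one after another with
the missed boxes of $V_\tau$, using Lemma~\ref{lem:fill}. The load that remains,
over all types, is at most $3\mu kN=3\eps N$ plus the left side of~(\ref{eq:dev}).

The remaining boxes, including those of $V_0$, have volume at most
$O(\eps)z+(\log W)^C$. Pack them by Lemma~\ref{lem:shelf}(a). In all, we have used
$m+N+O(\eps)z+(\log W)^C$ containers, which is at most
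$(1+\ln\frac43+O(\eps))\LP+(\log W)^C$. It remains to rescale $\eps$.
\end{proof}

When the additive term matters, the optimum is small enough for enumeration.

\begin{coro}\label{cor:quasi}
For every fixed $\eps>0$, a packing into $(1+\ln\frac43+\eps)\OPT+C$ containers can
be computed in time $n^{(\log W)^C}$. This time is quasi-polynomial if $W$ is
quasi-polynomial in $n$.
\end{coro}

\begin{proof}
Run the algorithm of Theorem~\ref{thm:main}. Its additive term is at most
$\eps\OPT$, unless $\OPT\le(\log W)^C$. For that case we give a second algorithm,
try it for every possible value $z$ of $\OPT$ in this range, and return the best
result.

Regard an optimal solution as a fractional packing of value $z$. The parameters and
the set $Q_0$ of Section~\ref{sec:param} depend only on $V$ and $z$. Apply
Lemma~\ref{lem:thin} independently to each container. There are at most $2|Q_0|+1$
lower types, and each has capacity at most $1/\delta$ in one container. So the
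total capacity of a type has variance at most $z/\delta^2$. In some outcome, the
capacities fall short of their means by a total of at most
$(2|Q_0|+1)\sqrt z/\delta\le\eps z+C$. In this outcome, round each side of a slot
that belongs to a $*$ down to a multiple of $\mu W$. This costs capacity at most
$2\eps z$. By~(\ref{eq:thinloss}), the medium and thin boxes still have a fractional
assignment with loss $O(\eps)z+C$.

Each container now holds at most $k$ rectangles from a known list of $n+C$. We
enumerate all $(n+C)^{kz}$ ways to choose them, and keep those that include every
big box and in which each container can be packed. The last test takes a constant
number of trials, since every coordinate may be taken to be a sum of sides. For each
choice we take a basic optimal assignment as in Section~\ref{sec:big}, which splits
only a constant number of boxes. We fill the slots by Lemma~\ref{lem:fill} and pack
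the rest by Lemma~\ref{lem:shelf}(a). The best choice uses $(1+O(\eps))z+C$
containers.
\end{proof}

\subsection{Three-Dimensional Strip Packing and Bin Packing}

Now each box $b$ also has a rational height $h(b)>0$, and $\vol(b)$ continues to
refer to its base. The SPP-$3$ asks for the lowest strip $[0,W]^2\times[0,H]$ that
holds all boxes. The OBPP-$3$ asks for the fewest containers $[0,W]^2\times[0,1]$.
Both are handled by the following lemma.

\begin{lemma}\label{lem:three}
Suppose that every height above $\eps$ is the reciprocal of an integer, and that the
boxes fit into a strip of height $H$. Then they can be packed in polynomial time into
$(4/3+O(\eps))H+(\log W)^C$ containers of height $1$.
\end{lemma}

\begin{proof}
The horizontal cross-sections of a packing of the strip form a fractional packing of
the bases, with value at most $H$ and demands $h(b)$. Hence the two-dimensional
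instance with $\lceil nh(b)\rceil$ copies of each base has $\LP\le nH+n$. Apply
Theorem~\ref{thm:lp} to it, identify the copies, divide the weights by $n$, and lower
the demands to $h(b)$. The result has value $z\le(1+\eps)H+C$. Apply
Theorem~\ref{thm:round}.

Open $\lceil y_\pi/(1-\eps)\rceil$ containers with the pattern $\pi$ as their floor
plan, $N\le(4/3+O(\eps))z+K$ in all. Above each slot there is a {\em column} of
height $1$. Split each set $V_\tau$ into at most $1/\eps$ groups: one for each height
above $\eps$, and one for all other boxes. Sort each group by nonincreasing height.

Ignore the slots of capacity at most $3\mu$. Fill the other columns of type $\tau$
one after another, each from a single group, as long as boxes of $V_\tau$ remain. A
column is filled in {\em tiers}. Each tier is obtained from Lemma~\ref{lem:fill} and
is as high as its first box. We stop when the next tier would not fit.

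Suppose that the slot has capacity $c$ and that the group does not run out in this
column. We claim that the boxes in the column satisfy
\[
 \sum h(b)\ell(b)\ge(1-\eps)(c-3\mu).
\]
For a group of height $1/j$ this is clear, as there are $j$ tiers. For the low group,
let $h_1\ge\dots\ge h_r$ be the heights of the tiers, and let $h_{r+1}$ be the height
of the next box. Then $h_2+\dots+h_{r+1}>1-h_1\ge1-\eps$. Every box in tier $i$ has
height at least $h_{i+1}$, and the claim follows.

A group runs out in at most $K/\eps$ columns, each of capacity at most $1$. By
Theorem~\ref{thm:round}(c), the boxes outside $V_0$ that are left over satisfy
$\sum h(b)\ell(b)\le3\mu kN+K/\eps$. Together with $V_0$, they have
$v:=\sum h(b)\vol(b)\le O(\eps)z+(\log W)^C$. Pack them into a strip by
Lemma~\ref{lem:shelf}(c), and cut it at the integer heights. Each piece takes one
container. So do the boxes crossed by one cut, because their bases are disjoint. This
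adds at most $2\lceil4v+8\rceil$ containers.
\end{proof}

\begin{theorem}\label{thm:three}
For every fixed $\eps>0$, the following can be computed in deterministic polynomial
time.
\begin{enumerate}
\item[(a)] A solution of the SPP-$3$ of height at most
$(\frac43+\eps)\OPT+(\log W)^C\max_b h(b)$.
\item[(b)] A solution of the OBPP-$3$ with at most
$(\frac43T_\infty+\eps)\OPT+(\log W)^C$ containers.
\end{enumerate}
\end{theorem}

\begin{proof}
For (a), scale the heights so that the largest is $\eps$. Apply
Lemma~\ref{lem:three}, stack the containers, and scale back.

For (b) we round the heights harmonically, as in~\cite{Caprara,KKR}. Let
$f(h):=1/\lfloor1/h\rfloor$ for $h>\eps$, and $f(h):=h$ otherwise. If positive
numbers $h_i$ have sum at most $1$, then $\sum_i1/\lfloor1/h_i\rfloor\le T_\infty$
\cite{LL}. So $f/T_\infty$ is a dual feasible function. Fekete and
Schepers~\cite{FS} show that a packable set of boxes stays packable when such a
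function is applied to the sizes in one direction. The contents of one container,
with their heights raised to $f(h(b))$, thus fit into a strip of height $T_\infty$.
Now apply Lemma~\ref{lem:three} with $H=T_\infty\OPT$. In both parts we finish by
rescaling $\eps$.
\end{proof}

\section{Conclusions}
\label{sec:conc}

Rounding rectangles to polylogarithmically many types costs a factor of exactly
$4/3$. As a result, lower bounds that look at one box at a time determine the optimum
of two-dimensional bin packing within a factor of $1.288$, up to the additive term,
and a matching packing can be found efficiently.

The size $W$ enters our bounds only through the powers of two in
Definition~\ref{def:grid}. They are needed for a box that falls slightly short of a
grid point at both ends, by amounts that range over many orders of magnitude from
one container to another. We do not know whether a loss of $4/3$ is possible with a
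constant number of types, which would remove the dependence on $W$. Our patterns
need not be guillotine patterns, so the conjecture of Bansal and Khan also remains
open.

\end{document}
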